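\documentclass{amsart}
\usepackage{amssymb,mathtools}
\usepackage[british]{babel}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{claim}{Claim}
\numberwithin{equation}{section}

\newcommand*{\RR}{\mathbb{R}}
\newcommand*{\ZFC}{{\normalfont\bf ZFC}}
\newcommand*{\bB}{\mathbf{B}}
\newcommand*{\bV}{\mathbf{V}}
\newcommand*{\cB}{\mathcal{B}}
\newcommand*{\cD}{\mathcal{D}}
\newcommand*{\cO}{\mathcal{O}}
\newcommand*{\cW}{\mathcal{W}}
\newcommand*{\cl}{\operatorname{cl}}
\newcommand*{\Tr}{\operatorname{Tr}}
\newcommand*{\Th}{\operatorname{Th}}
\newcommand*{\Hard}{\operatorname{Hard}}
\newcommand*{\Loop}{\operatorname{Loop}}
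\newcommand*{\emb}{\trianglelefteq}

\title{Borel orders and Fra\"iss\'e's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By Laver's solution of Fra\"iss\'e's conjecture, the countable linear orders are well quasi ordered by embeddability. In 1990, Louveau and Saint-Raymond asked whether this extends to Borel linear orders. They gave a positive answer for suborders of $\RR^\omega$, assuming hyperprojective determinacy. We prove in $\ZFC$ that the class of all Borel linear orders is better quasi ordered. As a consequence, the characterization of well orders by embeddings between initial segments extends from countable to Borel orders.
\end{abstract}

\maketitle

\section{Introduction}

Embeddability is the most basic way to compare linear orders. R.~Fra\"iss\'e conjectured that its restriction to countable orders is a well quasi order (wqo), i.\,e.~that it has no infinite descending chains and no infinite antichains. This was confirmed by R.~Laver~\cite{laver}. The axioms behind Laver's theorem have been studied in depth \cite{shore,montalban-fraisse,freund,fkm}. In this context, A.~Freund and D.~Manca~\cite{fm} call a linear order a \emph{weak well order} if none of its initial segments embeds into a strictly shorter one. They observe that Fra\"iss\'e's conjecture makes every countable weak well order well founded, and that their argument needs countability because the conjecture fails for arbitrary orders. Indeed, there are infinite descending chains of suborders of $\RR$, by B.~Dushnik and E.~Miller~\cite{dushnik-miller}. These examples are built from a well order of the continuum. One may thus hope that the conjecture remains true for orders that are given explicitly.

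\begin{definition}
A \emph{Borel order} is a Borel subset $L$ of a Polish space with a Borel linear order relation. A \emph{labelling} in a quasi order $Q$ is a map $g:L\to Q$ with countable range and Borel fibres. We say that $(L,g)$ embeds into $(L',g')$ if some strictly increasing $e:L\to L'$ validates $g(x)\leq g'(e(x))$ for all $x\in L$.
\end{definition}

A.~Louveau and J.~Saint-Raymond~\cite{lsr90} posed the problem whether the Borel orders are wqo under embeddability. They proved this for the Borel orders that embed into the lexicographic power $\RR^\omega$. Their proof works in $\ZFC$ for $\RR^2$, while it uses projective determinacy for $\RR^n$ and hyperprojective determinacy for $\RR^\omega$. The general case lies far beyond these powers. By L.~Harrington, D.~Marker and S.~Shelah~\cite{hms}, every Borel order has a Borel embedding into the lexicographic order $2^\alpha$ for some $\alpha<\omega_1$, and $\RR^\omega$ corresponds to $\alpha=\omega^2$. To our knowledge, the literature has no result for larger $\alpha$ and no proof in $\ZFC$ even for $\RR^3$.

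We solve the problem in full and without additional axioms. Write $[M]^\omega$ for the space of infinite subsets of an infinite $M\subseteq\omega$, and put $N^-=N\setminus\{\min N\}$. An \emph{array} is a locally constant map $N\mapsto q_N$ from some $[M]^\omega$ into a quasi order. It is \emph{bad} if $q_N\not\leq q_{N^-}$ holds for all $N$. A \emph{better quasi order} (bqo) is a quasi order without bad arrays. Every bqo is a wqo.

\begin{theorem}[$\ZFC$]\label{thm:main}
The Borel orders are better quasi ordered by embeddability. More generally, this holds for the Borel orders with labellings in any given bqo.
\end{theorem}

The characterization that was mentioned above can now be extended.

\begin{corollary}
A Borel order is a weak well order precisely if it is a well order.
\end{corollary}
\begin{proof}
We argue as in~\cite{fm}. An embedding of an initial segment into a shorter one can be iterated to give a descending sequence. Conversely, if we have $x_0>x_1>\ldots$ in a Borel order, the segments $\{x\,|\,x<x_i\}$ are Borel orders. By the theorem, one of them embeds into a later and hence shorter one.
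\end{proof}

Embeddings between suborders of $2^\alpha$ are naturally described by games of length~$\alpha$. However, $\ZFC$ does not prove the determinacy of Borel games of length $\omega\cdot2$. Our way around this obstacle is to show that each Borel subset of $2^\alpha$ is equivalent to an \emph{automaton}, in which only countably many situations can occur. In Section~\ref{sect:automata} we show that games between automata are determined and that automata are bqo. Section~\ref{sect:stages} is concerned with Borel conditions at a single limit level. It is used in Section~\ref{sect:terms}, where automata are put into a normal form. In Section~\ref{sect:borel} we prove that embeddability of a normal form is an analytic condition. A reflection argument then yields the desired automaton. By the same method, the sections of a Borel set that contain a given order form an analytic set (Corollary~\ref{cor:analytic}).

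We use the following standard facts (see~\cite{pequignot}). Well orders and finite quasi orders are bqo, and so are finite products of bqos. In a wqo, each upward closed set is generated by finitely many elements, and the downward closed sets are well founded under inclusion. For a countable bqo $Q$, the downward closed sets form a countable bqo $\cD(Q)$. From now on, $Q$ denotes a countable bqo. A family of sets $\bB=(B_q)_{q\in Q}$ is always assumed to be monotone, in the sense that $q\leq q'$ entails $B_{q'}\subseteq B_q$.

\section{Automata are better quasi ordered}\label{sect:automata}

In this section, we introduce two games and a class of objects for which they are determined. We then use winning strategies to refute the existence of bad arrays.

An \emph{arena} is a non-empty set of transfinite sequences, of length bounded by a countable ordinal, that is closed under initial segments and unions of chains. Its elements are called \emph{nodes}. The maximal nodes or \emph{leaves} carry labels. Any other node $u$ is either a \emph{fork}, with the two successors $u0$ and $u1$, or a \emph{choice}, with any number of successors. We view $2^\alpha$ as the set of leaves of an arena without choices. The arena $Z*2^\alpha$ begins with the choice of an element of $Z$ and continues as $2^\alpha$.

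In the game $G(A,B)$, Player~I moves through the arena $A$ and Player~II moves through $B$. They start at the roots and take unions at limit stages. When they have reached $u$ and $v$, the rules are as follows:
\begin{itemize}
\item If $u$ is a choice, I moves to one of its successors.
\item If $u$ is a fork, II names a fork $v'\sqsupseteq v$. Then I picks $i<2$, and the players move to $ui$ and $v'i$.
\item If $u$ is a leaf, II names a leaf $v'\sqsupseteq v$. She wins if $v'$ accepts the label of $u$.
\end{itemize}
Player~II loses if she cannot move. For labels from $Q$, a leaf with label $q'$ accepts all $q\leq q'$. More generally, $B$ may come with a family $\bB$, where $B_q$ is the set of leaves that accept~$q$. We write $A\leq B$ if II has a winning strategy. Since strategies can be composed, this relation is transitive. Arenas with $A\leq B\leq A$ are called equivalent.

\begin{lemma}\label{lem:embedding}
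If we have $(2^\alpha,g)\leq(2^\alpha,g')$ as arenas, then $g\leq g'\circ e$ holds for a strictly increasing map $e:2^\alpha\to2^\alpha$.
\end{lemma}
\begin{proof}
Let $e(x)$ be the leaf that a winning strategy reaches when I plays $x$. For $x<x'$, the two plays agree until II names some fork $v'$, and then they go on to $v'0$ and $v'1$, respectively.
\end{proof}

We now define the arenas that we call \emph{machines}. A single leaf, a single fork and a single choice with countably many options are machines. Furthermore, let $L$ be a countable set, let $A_s$ for $s\in\omega^{<\omega}$ be machines with labels in $\omega\sqcup L$, and let $F:\omega^\omega\to L$ be Borel. Then the following \emph{iteration} is a machine. One begins with a run of $A_{\langle\rangle}$. When a run of $A_s$ ends with label $k\in\omega$, it is followed by a run of $A_{s^\frown k}$. When it ends with a label from $L$, we have reached a leaf with that label. After infinitely many runs with results $k_0,k_1,\ldots$, we reach a leaf with label $F(k_0,k_1,\ldots)$. To make the runs non-empty, we put a choice with a single option in front of each~$A_s$. Such trivial choices will otherwise be ignored.

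Each node of a machine has a \emph{phase}. In the three basic cases, this is the node itself. In an iteration, the phase of a leaf is its label, while the phase of a node within the run of $A_s$ consists of $s$ and its phase in $A_s$. The following holds by induction on machines. There are countably many phases. The part above a node is a machine that depends only on the phase of this node. The phase of the union of an increasing $\omega$-sequence of nodes is a Borel function of their phases. For the last point, note that the components $s$ either stabilize or converge to an argument of $F$, unless a leaf is reached.

An arena is \emph{irreducible} if it begins with a fork or is a leaf. If an irreducible arena lies below a choice between certain arenas, it lies below one of them, which is selected by II's first move. Each machine is equivalent to a countable choice between irreducible machines, namely the parts above the first forks or leaves on its runs.

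\begin{lemma}\label{lem:det}
Consider machines $A,B$ and a set $R$ of pairs of a label of $A$ and a phase of $B$. Modify $G(A,B)$ so that II starts at a given node and the play ends when I reaches a leaf, with a win for II if his label and her phase form a pair in~$R$. Then II has a winning strategy or I has a Borel winning strategy.
\end{lemma}
\begin{proof}
We use induction on $A$. In the basic cases, the game is finite and only phases matter. Let $A$ be the iteration of machines $A_s$. Say that I can force a set $O$ at $(s,p)$ if he has a strategy for $A_s$, with II starting in phase $p$, under which any play that II completes ends with a pair from~$O$.

We consider an auxiliary game of length $\omega$, in the style of A.~Blass~\cite{blass}. At $(s,p)$, Player~I offers a set that he can force. Then II picks a pair $(k,p')$ from this set, or loses if there is none. For $k\in\omega$ they continue at $(s^\frown k,p')$. Otherwise the play ends, and II wins if $(k,p')\in R$. She wins an infinite play if the label and the phase at the limit form a pair in $R$. This game is Borel, so it is determined by Martin's theorem \cite[Theorem~20.5]{kechris}.

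A winning strategy for I involves only countably many positions. Together with the strategies from the induction hypothesis, it yields a Borel winning strategy in the original game. Now assume that II has a winning strategy. At a given position, let $O$ consist of the pairs with which she would answer some offer. Then I cannot force the complement of $O$. By the induction hypothesis, II can play against $A_s$ so as to end in $O$. She then pretends that a suitable offer has been made and continues.
\end{proof}

In the second game, the outermost iteration is made visible. A \emph{system} $T$ has a rooted tree of height at most $\omega$, whose elements we call \emph{sites}. Each infinite branch has a label in $Q$. Each site $s$ has an arena $T(s)$, its \emph{block}. The leaves of $T(s)$ are labelled by children of $s$ or by \emph{variables}, and each child occurs. An \emph{automaton} is a system whose blocks are machines and whose labelling of branches is Borel.

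The game between systems $S$ and $T$ proceeds in rounds, beginning at the roots. At sites $s$ and $t$, one plays $G(S(s),J)$, where $J$ is the choice between all blocks $T(t')$ with $t'\geq t$. Here any child accepts any child, while a variable accepts only itself. Player~II must win each round. If a round ends with variables, she has won the game. Otherwise the next round starts at the children that were reached. After infinitely many rounds, II wins if her branch accepts the label of I's branch. We write $S\emb T$ if she has a winning strategy. This relation is transitive as well.

For a system $T$ without variables, let $T^\flat$ be the arena that is obtained by concatenating the blocks. It is a machine if $T$ is an automaton. Clearly $S\emb T$ entails $S^\flat\leq T^\flat$. The auxiliary game from the last proof also applies to the game between two automata, with pairs of sites at the place of the pairs $(s,p)$. So this game is determined, and if I wins, then he has a Borel winning strategy.

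\begin{theorem}\label{thm:bqo}
The automata with labels in $Q$ and variables from a fixed finite set are bqo under $\emb$. The same holds with variables $x_0,x_1,\ldots$ if we modify the game so that $x_j$ accepts all $x_i$ with $i\leq j$.
\end{theorem}
\begin{proof}
We first describe two procedures, which we call races.

For the \emph{inner race}, we are given machines $A_n$ and a strategy $\tau_n$ for I in each game $G(A_n,A_{n+1})$. By transfinite recursion, we construct nodes $u_n\in A_n$ and partial plays according to $\tau_n$ that have reached positions $(u_n,v_n)$ with $v_n\sqsubseteq u_{n+1}$. We start at the roots and take unions at limits. At each stage, every $n$ gets a colour. If $u_n$ is a leaf or a choice, the colour is `leaf' or `choice'. If $u_n$ and $u_{n+1}$ are forks, the colour is the bit with which $\tau_n$ answers the move $u_{n+1}$. In the remaining case it is~$*$. Note that consecutive numbers cannot both have colour $*$.

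We stop if the sequence of colours is not eventually constant or is eventually `leaf'. Otherwise, we consider the largest final segment of $\omega$ on which the colour is constant. For $n$ in this segment, we let $\tau_n$ make its choice, or we let II name $u_{n+1}$ and let $\tau_n$ answer. All other $n$ wait. The condition $v_n\sqsubseteq u_{n+1}$ is preserved, because all answers are the same bit. Each $u_n$ is extended only countably often, so the race stops at a countable stage. If $n$ and $n+1$ end with colour `leaf', II can complete the play against $\tau_n$ by naming $u_{n+1}$.

For the \emph{outer race}, we are given automata $T_n$ and strategies for I in the games between $T_n$ and $T_{n+1}$. We construct sites $s_n$ of $T_n$ and partial plays according to these strategies that have reached $(s_n,t_n)$ with $t_n\leq s_{n+1}$. At limits we take unions. If some $s_n$ has become an infinite branch, then so has $s_{n+1}$. In this case we stop, with colours `infinite' and `finite'. Otherwise we run the inner race on the blocks $T_n(s_n)$, using the strategies that I would follow in the next round if II stays within $T_{n+1}(s_{n+1})$. We take the colours at which it stops, with `leaf' split into `child' and `variable'. Unless they are eventually `child', we stop. If they are, all $n$ in the largest final segment of this colour complete the round and pass to the children that were reached. The other $n$ discard the inner race and wait. Again, the race stops at a countable stage.

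Now assume that $N\mapsto T_N$ is a bad array. Fix a Borel winning strategy for I for each of the countably many pairs $(T_N,T_{N^-})$. Given $N$, run the outer race on $T_N,T_{N^-},T_{N^{--}},\ldots$ and let $c(N)$ be the last colour of the index $0$. If $c(N)$ is `infinite' or `variable', let $\ell(N)$ be the label of the branch or the variable that was reached. In both races, the stopping rules depend only on final segments, and what happens at $n$ depends only on the indices $m\geq n$. Hence the race for $N^-$ is obtained from the one for $N$ by deleting the first index. In particular, the last colours in the race for $N$ are $c(N),c(N^-),\ldots$

The races are recursions with Borel steps that stop at a countable stage, on any input in any forcing extension. So the fibres of $c$ and $\ell$ have $\boldsymbol\Sigma^1_2$- and $\boldsymbol\Pi^1_2$-definitions that remain equivalent in all forcing extensions. Such sets are universally Baire and hence completely Ramsey~\cite{fmw}. We thus find $M$ such that $c$ is constant and $\ell$ is locally constant on $[M]^\omega$. By the stopping rules, the value of $c$ must be `infinite' or `variable'. As the strategies are winning, we get $\ell(N)\not\leq\ell(N^-)$ for all $N\in[M]^\omega$. This is a bad array of labels or variables, which cannot exist.
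\end{proof}

The idea of chaining strategies for Player~I goes back to Martin and Monk, and it was applied to bqos by F.~van Engelen, A.~Miller and J.~Steel~\cite{ems}. In their setting, all games advance at the same time. Here we only move a final segment of games that happen to agree. The other games can wait, since II is allowed to skip ahead.

\section{Borel functions and analytic targets}\label{sect:stages}

The aim of this section is an analytic criterion under which a Borel function can be realized in a family of analytic sets, even though an opponent selects the sites.

Consider a tree of sites whose levels $X_0,X_1,\ldots$ are Polish spaces with continuous predecessor maps. The infinite branches form a Polish space $Y\subseteq\prod_nX_n$. We write $y|n$ for the site of $y$ on level $n$. For $S\subseteq X_n$ we put $S^\uparrow=\{y\,|\,y|n\in S\}$. The tree of sites on branches from $V\subseteq Y$ is denoted by $\Tr(V)$, and $[W]$ is the set of branches of a subtree $W$.

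We work relative to an oracle $z$ that computes presentations of these spaces and maps. A site or branch $y$ is \emph{low} if we have $\omega_1^{y\oplus z}=\omega_1^z$. The low branches form a $\Sigma^1_1(z)$-set, and their sites are low. We need two standard facts (see~\cite{sacks}), of which the second is Gandy's basis theorem.
\begin{enumerate}[label=(L\arabic*)]
\item A low element of a $\Pi^1_1(z)$-set lies in a $\Delta^1_1(z)$-subset.
\item A non-empty $\Sigma^1_1(z)$-set of branches has a low element. If it contains a branch through a low site $u$, then it contains a low branch through $u$.
\end{enumerate}

Let $P\subseteq\omega^\omega$ be closed and non-empty. A Borel map $h:P\to Q$ is \emph{homogeneous} if each non-empty open $O\subseteq P$ admits a continuous $f:P\to O$ with $h\leq h\circ f$. For a family $\bB$ of subsets of $Y$, the \emph{$h$-game} is played as follows. First II plays a non-empty set $V_0$. In round $n$, Player~I plays a site $u_n\in\Tr(V_n)$, strictly above his previous site, and a digit $a(n)$ such that $a{\upharpoonright}(n+1)$ extends to an element of $P$. Then II plays a set $V_{n+1}$ with $u_n\in\Tr(V_{n+1})$. All $V_n$ must be $\Sigma^1_1(z)$-sets of low branches from $\bigcup_qB_q$. Player~II wins if the branch through the $u_n$ lies in $B_{h(a)}$.

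\begin{proposition}\label{prop:hard}
For each homogeneous $h$ there are a real $r$ and a property $\Hard^z(\bB)$ of $\Sigma^1_1(z)$-families $\bB$, for oracles $z\geq_Tr$, which is $\Sigma^1_1$ uniformly in $z$ and an index of $\bB$, such that we have the following:
\begin{enumerate}[label=(\alph*)]
\item If $\Hard^z(\bB)$ holds, then II has a winning strategy in the $h$-game.
\item Assume that $f:P\to Y$ validates $f(a)\in B_{h(a)}$ for all $a\in P$, and that $f^{-1}(S^\uparrow)$ is open for each $\Delta^1_1(z)$-set $S\subseteq X_n$. Then $\Hard^z(\bB)$ holds.
\end{enumerate}
\end{proposition}

We need some preparations. Fix $\xi<\omega_1$ such that the fibres of $h$ are $\boldsymbol\Sigma^0_{1+\xi}$. By simultaneous recursion, a \emph{formula} $\varphi=(q;K)$ consists of a label $q\in Q$ and a countable set $K$ of cones, called its children. A \emph{cone} $\langle\gamma\rangle\varphi$ consists of a \emph{level} $\gamma<\xi$ and a formula whose children have level at least $\gamma$. A \emph{model} is a set with a family $\bB$ of subsets and an increasing sequence of topologies $\cO_\gamma$ for $\gamma<\xi$. In a model we put
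\[
\|(q;K)\|=B_q\cap\bigcap\nolimits_{c\in K}\|c\|,\qquad\|\langle\gamma\rangle\varphi\|=\text{the $\cO_\gamma$-closure of }\|\varphi\|.
\]
We write $c\leq c'$ if the level of $c$ is at most that of $c'$ and $\|c'\|\subseteq\|c\|$ holds in all models. Cones are a variant of the nested trees of T.~Kihara and A.~Montalb\'an~\cite{km}.

\begin{lemma}\label{lem:cones}
The cones are bqo.
\end{lemma}
\begin{proof}
Call $(c,c')$ critical if the level of $c$ is at most that of $c'$ but we have $c\not\leq c'$. In this case $(c,c'')$ is critical for any child $c''$ of $c'$. Indeed, $\|c''\|\subseteq\|c\|$ entails $\|c'\|\subseteq\|c\|$, since $\|c\|$ is closed at the level of $c'$.

Given a bad array, we may assume that all pairs $(c_N,c_{N^-})$ are critical, as the ordinals are bqo. We run a race in which each $n$ carries a cone $c_n$ with label $q_n$, and all $(c_n,c_{n+1})$ are critical. For $q_n\not\leq q_{n+1}$, the colour of $n$ is `final'. Otherwise, some child of $c_n$ lies below no child of $c_{n+1}$. Let $d_n$ be the first one in a fixed enumeration. The colour is `move' if $d_{n+1}$ is defined and $(d_n,d_{n+1})$ is critical, and $*$ if not. It cannot be eventually $*$, since the levels of the $d_n$ would descend. If it is eventually `move', we replace $c_n$ by $d_n$ on the largest final segment of this colour. Otherwise we stop. Each $n$ moves finitely often. As in the proof of Theorem~\ref{thm:bqo}, we obtain a bad array in $Q$.
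\end{proof}

We also use the true stage relations of A.~Day, N.~Greenberg, M.~Harrison-Trainor and D.~Turetsky \cite[Section~2]{dght}, which build on~\cite{dsr,montalban-stages}. Finite sequences of digits will be called stages. Relative to any oracle in which $\xi$ is recursive, there are partial orders $\preceq_\gamma$ on $\omega^{\leq\omega}$, for $\gamma\leq\xi$, with the following properties. We write $[\sigma]_\gamma=\{a\in\omega^\omega\,|\,\sigma\prec_\gamma a\}$.
\begin{enumerate}[label=(S\arabic*)]
\item The order $\preceq_0$ is the initial segment relation $\preceq$. The orders shrink as $\gamma$ grows. The $\preceq_\gamma$-predecessors of any element are linearly ordered by $\preceq_\gamma$.
\item Each $a\in\omega^\omega$ has infinitely many $\prec_\xi$-predecessors.
\item Each set that is $\Sigma^0_{1+\gamma}$ in the oracle is a union of sets $[\sigma]_\gamma$.
\item For stages with $\sigma\preceq_\gamma\tau\preceq_\gamma\upsilon$ and $\sigma\preceq_{\gamma+1}\upsilon$, we have $\sigma\preceq_{\gamma+1}\tau$.
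\item For each stage $\sigma$ and limit $\lambda\leq\xi$, there is $\gamma<\lambda$ such that $\sigma\preceq_\gamma\tau$ entails $\sigma\preceq_\lambda\tau$ for all $\tau$.
\end{enumerate}
By (S5), stages $\sigma\prec\tau$ have a largest $\gamma$ with $\sigma\prec_\gamma\tau$, which we denote by $d(\sigma,\tau)$. Also by (S5), the set $\Gamma(\sigma)=\{d(\sigma,\tau)\,|\,\sigma\prec\tau\}$ is finite, since it cannot accumulate at a limit ordinal.

\begin{proof}[Proof of Proposition~\ref{prop:hard}]
\emph{Step 1: analysis of $h$.} Consider the models on $P$ with sets $\{a\,|\,h(a)\geq q\}$ in which each $\cO_\gamma$ is generated by countably many $\boldsymbol\Sigma^0_{1+\gamma}$-sets. Call a cone refutable if it is empty in one of them. The refutable cones are upward closed, so that they are generated by finitely many. Pick a model for each of these. We take the true stage relations for an oracle in which the generators of the chosen topologies and the fibres of $h$ are effective sets of their classes. In this step, we work in the model on $P$ whose topologies are generated by the sets $[\sigma]_\gamma$. By (S3), it refines the chosen models. So all refutable cones are empty in it.

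Say that $\sigma$ is \emph{good for} $a\in P$ if we have $\sigma\prec_\xi a$, the map $h$ is constant on $P\cap[\sigma]_\xi$, and any cone $c$ of any level $\gamma$ validates
\[
[\sigma]_\gamma\cap\|c\|\neq\emptyset\quad\Rightarrow\quad a\in\|c\|.
\]
All sufficiently long $\sigma\prec_\xi a$ are good for $a$. Indeed, the cones with $a\notin\|c\|$ are generated by finitely many $c_i$, say of levels $\gamma_i$. As $\|c_i\|$ is closed at level $\gamma_i$, it misses $[\sigma]_{\gamma_i}$ for long $\sigma\prec_\xi a$. For $c\geq c_i$ of level $\gamma$, we have $\|c\|\subseteq\|c_i\|$ and $[\sigma]_\gamma\subseteq[\sigma]_{\gamma_i}$.

Fix a stage $\sigma_0$ that is good for some point. From now on, we only consider stages that extend $\sigma_0$. A stage $\tau$ is \emph{active} if some $\sigma\preceq_\xi\tau$ is good for some point. The shortest such $\sigma$ is denoted by $\tau^*$. We call $\tau$ \emph{initial} if $\tau=\tau^*$. For initial $\sigma$, pick $a_\sigma$ for which it is good, and put $q_\sigma=h(a_\sigma)$. If $a\in P$ extends $\sigma_0$, then all long $\tau\prec_\xi a$ are active with $h(a)=q_{\tau^*}$. For initial stages $\sigma\prec\tau$ we have $d(\sigma,\tau)<\xi$.

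Until the end of Step~3, all stages are initial. For $\nu<\omega_1$ we define formulas
\[
\varphi^\nu_{\sigma,\gamma}=\big(q_\sigma;\ \{\langle\delta\rangle\varphi^\mu_{\tau,\delta}\,|\,\mu<\nu,\ \sigma\prec\tau,\ \delta=d(\sigma,\tau)\geq\gamma\}\big).
\]
We get $a_\sigma\in\|\varphi^\nu_{\sigma,\gamma}\|$ by induction on $\nu$, because $\sigma$ is good for $a_\sigma$ and $a_\tau\in[\sigma]_{d(\sigma,\tau)}$. Hence no cone $\langle0\rangle\varphi^\nu_{\sigma_0,0}$ is refutable. Let $r$ code $\xi$, $Q$ and the initial stages with their values of $d$ and $q$.

\emph{Step 2: the property.} We suppress the oracle $z$. Following Louveau~\cite{louveau}, we define classes of $\Delta^1_1$-subsets of $Y$. The class $\Sigma_0$ consists of the unions of $\Delta^1_1$-sequences of sets $S^\uparrow$. For $\gamma>0$, the class $\Sigma_\gamma$ consists of the unions of $\Delta^1_1$-sequences of sets whose complements lie in $\bigcup_{\delta<\gamma}\Sigma_\delta$. These classes increase and are closed under finite intersections and $\Delta^1_1$-unions. Their sets of indices are $\Pi^1_1$, uniformly in $\gamma<\xi$. Let $\cl_\gamma$ be the closure in the topology generated by $\Sigma_\gamma$. It maps $\Sigma^1_1$-sets to $\Sigma^1_1$-sets, uniformly. We need two facts about $\Sigma^1_1$-sets $E$ and $C$:
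\begin{gather}
\text{if $u$ is low and $u\in\Tr(\cl_\gamma E)$, then $u\in\Tr(E)$,}\label{eq:low}\\
\text{if $C=\cl_\delta C$ and $\delta<\gamma$, then $C\cap\cl_\gamma E\subseteq\cl_\gamma(C\cap E)$.}\label{eq:absorb}
\end{gather}
For \eqref{eq:low}, note that a low $u\notin\Tr(E)$ lies in a $\Delta^1_1$-set $S$ with $S^\uparrow\cap E=\emptyset$, by (L1). For \eqref{eq:absorb}, let $O\in\Sigma_\gamma$ miss $C\cap E$. The $\Sigma^1_1$-set $O\cap E$ is covered by sets from $\Sigma_\delta$ that miss~$C$. By $\Pi^1_1$-selection and separation, it is covered by a single such set $O'$. Then $O\setminus O'\in\Sigma_\gamma$ misses $E$ and hence $\cl_\gamma E$. So $O$ misses $C\cap\cl_\gamma E$.

Now put
\[
F^\nu_\sigma=B_{q_\sigma}\cap\bigcap\{\cl_{d(\sigma,\tau)}F^\mu_\tau\,|\,\mu<\nu,\ \sigma\prec\tau\}.
\]
These sets decrease with $\nu$, and their limits satisfy $F_\sigma\subseteq B_{q_\sigma}\cap\cl_{d(\sigma,\tau)}F_\tau$. The process is governed by the statements `$O\cap F^\nu_\sigma=\emptyset$' for $O\in\bigcup_\gamma\Sigma_\gamma$. They are generated by a monotone $\Pi^1_1$-induction on the natural numbers. By Spector's theorem (see~\cite{sacks}), such an induction has a $\Pi^1_1$ fixed point, and each element enters at a recursive stage. Thus the sets $F_\sigma$, and the sets $F^\nu_\sigma$ for recursive $\nu$, are uniformly $\Sigma^1_1$. Also, $F_\sigma=\emptyset$ entails $F^\nu_\sigma=\emptyset$ for a recursive $\nu$. We declare that $\Hard^z(\bB)$ means $F_{\sigma_0}\neq\emptyset$.

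\emph{Step 3: proof of (b).} Let $E^\nu_{\sigma,\gamma}$ be the value of $\varphi^\nu_{\sigma,\gamma}$ in the model on $Y$ that is given by $\bB$ and the operations $\cl_\gamma$. Put
\[
C^\nu_{\sigma,\gamma}=\bigcap\{\cl_{d(\sigma,\tau)}F^\mu_\tau\,|\,\mu<\nu,\ \sigma\prec\tau,\ d(\sigma,\tau)<\gamma\}.
\]
As $\Gamma(\sigma)$ is finite, this set is equal to $Y$ or closed at some level below $\gamma$. We show $E^\nu_{\sigma,\gamma}\cap C^\nu_{\sigma,\gamma}\subseteq F^\nu_\sigma$ by induction on recursive $\nu$. Let $y$ lie in the left side, and consider $\mu<\nu$ and $\tau\succ\sigma$ with $\delta=d(\sigma,\tau)\geq\gamma$. The induction hypothesis gives $y\in F^\mu_\sigma$. For any $\upsilon\succ\tau$ with $d(\tau,\upsilon)<\delta$, we have $d(\sigma,\upsilon)\geq d(\tau,\upsilon)$. Hence we get $y\in C^\mu_{\tau,\delta}$. We also have $y\in\cl_\delta E^\mu_{\tau,\delta}$. By \eqref{eq:absorb} and the induction hypothesis, we obtain $y\in\cl_\delta F^\mu_\tau$, as needed.

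So if $\Hard^z(\bB)$ fails, then $\langle0\rangle\varphi^\nu_{\sigma_0,0}$ is empty in $Y$ for some $\nu$. For $f$ as in (b), the preimages of the countably many sets in $\Sigma_\gamma$ are $\boldsymbol\Sigma^0_{1+\gamma}$. They generate a model on $P$ in which the value of each cone is mapped into its value in $Y$. Thus our cone is refutable, against Step~1.

\emph{Step 4: proof of (a).} As $h$ is homogeneous, II can continuously translate the digits of I into an element of $P$ that extends $\sigma_0$ and has a label at least as large. We now write $a$ for this element. Player~II treats the active initial segments $\tau$ of $a$ in turn, finitely many per round. For each she defines a $\Sigma^1_1$-set $V_\tau$ of low branches and a finite sequence $w_\tau$, and she always plays the most recent set. Write each $B_q$ as the projection of a $\Pi^0_1$-subset of $Y\times\omega^\omega$, whose second coordinates we call witnesses. Player~II ensures the following:
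\begin{enumerate}[label=(\roman*)]
\item We have $V_\tau\subseteq F_{\tau^*}$, and each $y\in V_\tau$ has a witness for $y\in B_{q_{\tau^*}}$ that extends~$w_\tau$.
\item If we have $\gamma\in\Gamma(\tau)\cap\xi$ and $\sigma$ is the last active stage with $\sigma\prec_{\gamma+1}\tau$, then we have $V_\tau\subseteq\cl_\gamma V_\sigma$.
\item If $\sigma$ is the last active stage with $\sigma\prec_\xi\tau$, then $w_\tau$ properly extends $w_\sigma$.
\end{enumerate}
She starts with the low elements of $F_{\sigma_0}$ and the empty sequence.

Assume that $\tau$ is to be treated and that $u$ is the current site. Let $s_1$ be the last active stage before $\tau$. Put $\gamma_i=d(s_i,\tau)$, and let $s_{i+1}$ be the last active stage before $\tau$ with $d(s_{i+1},\tau)>\gamma_i$, as long as there is one. This gives $s_1,\ldots,s_m$. For $i<m$, we have $s_{i+1}\prec_{\gamma_i+1}s_i$ by (S1) and (S4). Consider the chain of active $\preceq_{\gamma_i+1}$-predecessors of $s_i$. Any element $\rho\succ s_{i+1}$ of this chain has $d(\rho,\tau)=\gamma_i$, by the choice of $s_{i+1}$, and hence $\gamma_i\in\Gamma(\rho)$. If we apply (ii) along the chain, we obtain
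\begin{equation}\label{eq:chain}
V_{s_i}\subseteq\cl_{\gamma_i}V_{s_{i+1}}.
\end{equation}
Let $C_i$ be the intersection of the sets $\cl_\gamma V_{s_j}$ with $j\leq i$ and $\gamma\in\Gamma(\tau)\cap\gamma_j$. It is equal to $Y$ or closed at a level below $\gamma_i$. We have $u\in\Tr(V_{s_i}\cap C_i)$ for all $i\leq m$. For $i=1$ this holds since $u\in\Tr(V_{s_1})$ and $V_{s_1}\subseteq C_1$. The induction step follows from \eqref{eq:chain}, \eqref{eq:absorb} and \eqref{eq:low}, as $u$ is low and $V_{s_{i+1}}\cap C_i=V_{s_{i+1}}\cap C_{i+1}$.

For $\gamma_m=\xi$ we have $\tau^*=s_m^*$. Pick a branch through $u$ in $V_{s_m}\cap C_m$ and a witness for it that extends $w_{s_m}$. Let $w_\tau$ be a longer initial segment of this witness. Let $V_\tau$ consist of the elements of $V_{s_m}\cap C_m$ that have a witness extending $w_\tau$. For $\gamma_m<\xi$, the stage $\tau$ is initial, and $d(s_m^*,\tau)\geq\gamma_m$ yields $V_{s_m}\subseteq F_{s_m^*}\subseteq\cl_{\gamma_m}F_\tau$. As before, we get $u\in\Tr(F_\tau\cap C_m)$. Let $V_\tau$ consist of the low elements of $F_\tau\cap C_m$, and let $w_\tau$ be empty. In both cases we have $u\in\Tr(V_\tau)$, in the second one by (L2). Condition (ii) holds since the stage $\sigma$ in question is $s_j$ for the least $j$ with $\gamma_j>\gamma$.

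Finally, let $y$ be the branch through the sites of I. For the active $\tau\prec_\xi a$, the sequences $w_\tau$ converge to some $w$. By (i), the pair $(y,w)$ is a limit of branches with witnesses for $B_{h(a)}$. Hence we have $y\in B_{h(a)}$.
\end{proof}

For two labels and the classes $\boldsymbol\Sigma^0_\xi$, criteria of this kind go back to the closed games of Louveau and Saint-Raymond~\cite{lsr87}. The use of closures along a system of tree relations in Step~4 follows D.~Lecomte~\cite{lecomte}.

\section{Normal forms for automata}\label{sect:terms}

In this section, we show that every automaton can be built by a well founded recursion in which the only source of new infinite branches is a certain kind of loop.

Let $T$ be a system without variables. An \emph{environment} $\bV$ assigns sets of sites $V_x$ to some variables $x$. Give the block of each site in $V_x$ an additional initial option that leads to a leaf with label $x$. We say that $S$ \emph{embeds at $u$ under $\bV$} if $S\emb T'$ holds for the part $T'$ of the resulting system above $u$. In this case $S$ also embeds at all predecessors of $u$. If I reaches a variable $x$ at the start of a round, by choices alone, II wins precisely if her site has an extension in $V_x$.

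\begin{definition}
The \emph{terms} are the automata that are generated as follows.
\begin{enumerate}[label=(T\arabic*)]
\item A variable $x$ is a term, with a single site whose block is a leaf with label $x$.
\item Given an irreducible machine $\pi$ with labels $j\in\omega$ and terms $\theta_j$, the term $\pi(\theta_j)_j$ has $\pi$ as the block of its root and $\theta_j$ above the child $j$. When $\pi$ is a leaf and its label leads to the variable $x$, we speak of the \emph{idle term} for $x$.
\item The \emph{join} of a non-empty countable set of terms is formed by identifying their roots. The new block is the choice between the old ones.
\item Let $h:P\to Q$ be homogeneous, and let $\eta$ be a join of terms from (T2), one of which is the idle term for $x$. The term $\Loop(h,x,\eta)$ begins like $\eta$. Each leaf with label $x$ is replaced by a \emph{return}. This is a choice of the next digit of a sequence $a\in P$, followed by the root block of a fresh copy of $\eta$, which is treated in the same way. A branch with infinitely many returns has label $h(a)$. Any other branch inherits its label from the last copy of $\eta$.
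\end{enumerate}
\end{definition}

Any term is a join of \emph{components} of the forms (T1), (T2) and (T4). It embeds at a site precisely if all its components do. If $\pi$ in (T2) is an arbitrary machine, the resulting automaton is equivalent to a join of terms from (T2), and we identify it with this join. Note that variables in terms are always reached from the root of a block by choices alone.

For a given loop and environment, we call a subtree $W$ of $T$ \emph{small} if there is an $m$ such that $\eta$ embeds at no site of $W$ on level $m$, when the environment is extended by $x:=W$. The same is then true on all higher levels.

\begin{lemma}\label{lem:escape}
Assume that $\Loop(h,x,\eta)$ embeds at $u$ and that $W_0,W_1,\ldots$ are small. Then there is a map $f$ from $P$ into the branches through $u$ such that $f(a)$ accepts $h(a)$ and lies in no $[W_i]$, and such that $f(a)|n$ depends only on $a{\upharpoonright}n$.
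\end{lemma}
\begin{proof}
We let I play the digits of $a$ against a winning strategy for II. In the successive copies of $\eta$ he attends to the trees $W_i$, to each of them infinitely often. Assume that II is at a site of $W_i$ where $\eta$ does not embed under $x:=W_i$. Her strategy wins all plays of this copy that do not end in a return. So some play must end in a return with II outside $W_i$, and I follows such a play. In all other cases he uses the idle term. Let $f(a)$ be the branch of II.
\end{proof}

\begin{theorem}\label{thm:normal}
For each automaton $T$ without variables, there is a term $\theta$ without variables such that we have $T\emb\theta\emb T$.
\end{theorem}
\begin{proof}
Consider subtrees $V_0\supseteq\ldots\supseteq V_{k-1}\supseteq C$ of $T$ and a site $s\in C$. We write $\bV$ for the environment $x_j:=V_j$ with $j<k$. Let $\Th(\bV,C,s)$ be the set of terms that embed at $s$ when $\bV$ is extended by $x_j:=C$ for all $j\geq k$. As the trees are nested, this set is downward closed in the second order from Theorem~\ref{thm:bqo}. So these sets are well founded under inclusion.

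An \emph{exit} is a site above $s$ that lies outside $C$ but has its parent in $C$. A \emph{problem} consists of data as above and a term $\eta_e$ for each exit $e$, which has variables among $x_0,\ldots,x_{k-1}$ and embeds at $e$ under $\bV$. For $t\geq s$ in $C$, let $T^C_t$ be the automaton that runs like $T$ from $t$ on, but continues as $\eta_e$ at each exit $e$. A \emph{solution at $t$} is a term $\theta$ with variables among $x_0,\ldots,x_{k-1}$ such that $T^C_t\emb\theta$ holds and $\theta$ embeds at $t$ under $\bV$. We show that each problem has a solution at $s$. The theorem is the case where $k=0$ and $C$ is the whole tree.

Take a counterexample for which $D=\Th(\bV,C,s)$ is minimal. Remove from $C$ all sites above $s$ that have a solution, together with their extensions, and assign these solutions to the new exits. A solution of the new problem would solve the old one at the same site. So we may assume that no $t\geq s$ in $C$ has a solution. By minimality, we get $\Th(\bV,C,t)=D$ for all these $t$. Each of them has a child in $C$, because otherwise its block and the terms $\eta_e$ would form a solution.

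\emph{Choice of a homogeneous function.} Say that a subtree $W\subseteq C$ is \emph{thin} if it has a base $b\in W$ with $b\geq s$, which is comparable to all sites in $W$, such that we have $\Th(\bV,W,b)\neq D$. Then $W$ cannot contain all of $C$ above any $t\geq b$. So $[W]$ is nowhere dense in $[C]$. For a countable family $\cW$ of thin trees and $t\geq s$ in $C$, let $G(\cW,t)$ be the set of branches of $C$ through $t$ that lie in no $[W]$ with $W\in\cW$. It is a dense $G_\delta$-set of branches through $t$.

Let $g$ be the labelling of $T$. Borel maps from zero-dimensional Polish spaces into $Q$ are wqo under continuous reducibility, by~\cite{ems} or by Theorem~\ref{thm:bqo} for automata without forks. Choose $\cW$ and $t$ for which the restriction of $g$ to $G=G(\cW,t)$ is minimal. Then we have:
\begin{equation}\label{eq:minimal}
\text{$g{\upharpoonright}G$ reduces to $g{\upharpoonright}G(\cW',t')$ for all $\cW'\supseteq\cW$ and all $t'\geq t$ in $C$.}
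\end{equation}
List $\cW$ as $W_0,W_1,\ldots$, inserting empty sets so that the base of a non-empty $W_n$ has level at most $n$ plus the level of $t$. For $y\in G$, put $t_0=t$ and let $t_{n+1}$ be the first site of $y$ that lies strictly above $t_n$ and outside $W_n$. If we code sites by numbers, then $y\mapsto(t_1,t_2,\ldots)$ is a homeomorphism of $G$ with a closed set $P\subseteq\omega^\omega$. It transforms $g$ into a map $h:P\to Q$, which is homogeneous by~\eqref{eq:minimal}.

\emph{Construction of a loop.} Let $e\in W_n$ lie above the base. We get a problem with trees $V_0,\ldots,V_{k-1},C,W_n$ and site $e$ if we assign $x_k$ to the exits of $W_n$ that lie in $C$, and the given terms to the other exits. Its set of terms is a proper subset of $D$. To see this, take $\psi\in D\setminus\Th(\bV,W_n,e)$ and replace $x_j$ by $x_{j+1}$ for all $j\geq k$. The result lies in $D$ but not in the new set. By minimality, the new problem has a solution $\theta_{n,e}$.

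For each site $t'\in C$ that can occur as $t_n$, we form a term $\zeta_{n,t'}$ with root block $T(t')$. Above a child $e$ we put $\eta_e$ if $e\notin C$, the variable $x_k$ if $e\in C\setminus W_n$, and $\theta_{n,e}$ if $e\in W_n$. This term lies in $\Th(\bV,C,t')=D$, and so does the idle term for $x_k$. Let $\eta\in D$ be the join of all these terms, and put $\Lambda=\Loop(h,x_k,\eta)$.

We have $T^C_t\emb\Lambda$. When I is at $t_n$, Player~II selects $\zeta_{n,t_n}$ in a fresh copy of $\eta$ and copies his moves for one round. If he stays in $W_n$, she follows a strategy for the solution $\theta_{n,e}$. If he leaves $C$, she continues this strategy or copies him. If he reaches a site $t_{n+1}\in C\setminus W_n$, she can reach the variable $x_k$. She then returns with the digit for $t_{n+1}$, which is allowed as $G$ is dense. When this happens infinitely often, his branch lies in $G$ and the two labels agree.

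\emph{The loop embeds.} To reach a contradiction, it remains to show that $\Lambda$ embeds at $t$ under $\bV$. If not, I has a winning strategy $\tau$. We construct countably many positions $p$ according to $\tau$, each at the beginning of a copy of $\eta$ and with II at a site $u(p)\in C$. The first is the initial position. Given $p$, call $u'\in C$ \emph{reachable} if some continuation of $p$ according to $\tau$ has its next return with II at $u'$. Such a site lies strictly above $u(p)$. For each reachable $u'$ we add one such continuation, including the digit, to our positions.

Let $W_p$ consist of the sites of $C$ that are comparable to $u(p)$ and have no reachable site below or equal to them. This tree is thin with base $u(p)$. Otherwise $\eta\in D$ would embed at $u(p)$ under $x_k:=W_p$. Let II play accordingly against $\tau$. As $\tau$ is winning, the play comes to a return. But then II is at a reachable site in $W_p$, which is absurd.

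Let $\cW'$ consist of $\cW$ and all $W_p$, and put $B_q=\{y\in G(\cW',t)\,|\,g(y)\geq q\}$. By \eqref{eq:minimal} and Proposition~\ref{prop:hard}, for a suitable oracle, II has a winning strategy in the $h$-game for $\bB$. We use it to defeat $\tau$. Assume that we are at $p$ with $u(p)\in\Tr(V)$ for her current set $V$, as is the case initially. A branch from $V$ through $u(p)$ does not lie in $[W_p]$. So it contains a reachable site $u'\in\Tr(V)$. We pass to the corresponding position, and we use $u'$ and the new digit as the next move of I in the $h$-game. The result is a play according to $\tau$ with infinitely many returns, in which the branch of II accepts $h(a)$. So II wins this play.
\end{proof}

\section{From Borel orders to automata}\label{sect:borel}

We now show that Borel sets are equivalent to automata and derive our main result. A property of points and countable families of sets is \emph{$\Sigma^1_1$ on $\Sigma^1_1$} if it defines an analytic set of parameters whenever the sets depend analytically on the parameter. Using a universal family, we see that it is then $\Sigma^1_1$ in the indices, relative to some real. We use the first reflection theorem \cite[Theorem~35.10]{kechris}: if such a property fails for some analytic sets, it fails for some Borel supersets, which can be taken $\Delta^1_1$ in the effective case. To keep families monotone, one replaces $B_q$ by $\bigcup_{q'\geq q}B_{q'}$.

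\begin{theorem}\label{thm:induction}
Let $\alpha$ be $1$ or a countable limit ordinal. The following holds for every countable bqo $Q$:
\begin{enumerate}[label=(\alph*)]
\item For each machine $A$ with labels in $Q$, the property $A\leq(2^\alpha,\bB)$ of families $\bB$ is $\Sigma^1_1$ on $\Sigma^1_1$.
\item For a non-empty Polish space $Z$ and a Borel map $g:Z\times2^\alpha\to Q$, the arena $(Z*2^\alpha,g)$ is equivalent to a machine with labels in $Q$.
\end{enumerate}
\end{theorem}

The proof is by induction on $\alpha$. For $\alpha=1$, the machine in (b) chooses one of the pairs of labels that occur and then forks. The property in (a) depends only on the two sets of labels that the leaves accept. It is upward closed in the wqo $\cD(Q)^2$, so that it is a finite union of countable intersections of conditions $i\in B_q$.

Now let $\alpha$ be a limit. Choose $0=\lambda_0<\lambda_1<\ldots$ with supremum $\alpha$ such that each difference $\beta_n=\lambda_{n+1}-\lambda_n$ is $1$ or a limit. Note that we have $\beta_n<\alpha$. We define a system $T$ with $T^\flat=Z*2^\alpha$. It has a root with block $Z*2^{\beta_0}$. For $n>0$, its sites of level $n$ form the space $X_n=Z\times2^{\lambda_n}$ and have block $2^{\beta_n}$. The branches form $Y=Z\times2^\alpha$. In the next two lemmas we assume the induction hypothesis, and environments involve finitely many variables. For a family $\cB$ of sets $S\subseteq X_n$ on various levels, a map into $Y$ is called \emph{$\cB$-continuous} if all preimages of the sets $S^\uparrow$ are open.

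\begin{lemma}\label{lem:definable}
For each term $\theta$, the statement that $\theta$ embeds at $u$ in $(T,\bB)$ under $\bV$ is $\Sigma^1_1$ on $\Sigma^1_1$ as a property of $u,\bB,\bV$.

Furthermore, let $\bB$, $\bV$ and $S\subseteq X_n$ be analytic, and assume that $\theta=\Loop(h,x,\eta)$ embeds at no site in $S$. Then there are countably many small Borel trees $W_i$ and a countable family $\cB$ of Borel sets such that no $\cB$-continuous $f:P\to S^\uparrow\setminus\bigcup_i[W_i]$ validates $f(a)\in B_{h(a)}$ for all $a\in P$.
\end{lemma}
\begin{proof}
We use induction on $\theta$. Variables and joins are immediate. For $\theta=\pi(\theta_j)_j$, let $A_j$ be the set of sites at which $\theta_j$ embeds. If we order the indices $j$ by $\theta_j\emb\theta_{j'}$, they form a bqo, and the family $(A_j)$ is monotone. As $\pi$ is irreducible, $\theta$ embeds at $u$ precisely if there is $u'\geq u$ with $\pi\leq(T(u'),(A_j))$. We conclude by part (a) of the theorem for the ordinals $\beta_n$.

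Now let $\theta=\Loop(h,x,\eta)$. Take an oracle $z$ that computes the real from Proposition~\ref{prop:hard}, the parameter from the induction hypothesis for $\eta$, and codes for $\bB$, $\bV$ and $S$. Smallness of a $\Sigma^1_1(z)$-tree is a $\Pi^1_1(z)$-condition, and it passes to subtrees. By reflection, each small $\Sigma^1_1(z)$-tree is contained in a small $\Delta^1_1(z)$-tree. (Reflection gives a set of sites, from which we keep those whose predecessors all lie in the set.) Let $W_i$ list the small $\Delta^1_1(z)$-trees. The set $G=Y\setminus\bigcup_i[W_i]$ is uniformly $\Sigma^1_1(z)$. We claim that
\begin{equation}\label{eq:loop}
\text{$\theta$ embeds at some site in $S$}\quad\Leftrightarrow\quad\Hard^z\big((B_q\cap G\cap S^\uparrow)_q\big).
\end{equation}
For $S=\{u\}$, this shows that embeddability is $\Sigma^1_1$ on $\Sigma^1_1$. The second part of the lemma follows by Proposition~\ref{prop:hard}(b), with $\cB$ the family of $\Delta^1_1(z)$-sets.

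The forward direction of \eqref{eq:loop} holds by Lemma~\ref{lem:escape} and Proposition~\ref{prop:hard}(b). For the converse, we first consider a $\Sigma^1_1(z)$-set $V\subseteq G$ of low branches and a site $u\in\Tr(V)$. Then $\eta$ embeds at $u$ under $x:=\Tr(V)$. Otherwise, (L1) gives a $\Delta^1_1(z)$-set $R\ni u$ of sites on the same level at which it does not embed. So $\Tr(V\cap R^\uparrow)$ is small and contained in some $W_i$. This is impossible, as $V\cap R^\uparrow$ is a non-empty subset of $G$.

Now take a winning strategy in the $h$-game, and start at a site in $S\cap\Tr(V_0)$. Against the $n$-th copy of $\eta$, Player~II uses a strategy that embeds $\eta$ at her current site under $x:=\Tr(V_n)$. If there is no return, she wins. At a return, she has advanced to a site in $\Tr(V_n)$. This site and the new digit form the next move of I in the $h$-game, and the answer is $V_{n+1}$. After infinitely many returns, her branch lies in $B_{h(a)}$.
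\end{proof}

\begin{lemma}\label{lem:approx}
Let $T$ be labelled by a Borel map $g:Y\to Q$. Consider finitely many terms $\psi_i$ without variables for which $\psi_i\emb T$ fails. Then there is an automaton $U$ without variables such that $T\emb U$ holds but each $\psi_i\emb U$ fails.
\end{lemma}
\begin{proof}
\emph{Recording the obstructions.} Let $\Psi$ be the countable set of terms that occur in the construction of the $\psi_i$. We construct environments $\bV^e$ that consist of Borel trees. Each has a starting level $n_e$, and no level is used twice. We begin with $\bV^0=\emptyset$ and $n_0=0$. For $n\geq n_e$ and $\theta\in\Psi$ with variables in the domain of $\bV^e$, we construct a Borel set $R(\theta,e,n)\subseteq X_n$ of sites at which $\theta$ does not embed under $\bV^e$. For a join, it will be the union of the sets for the components. We also collect a countable family $\cB$ of Borel sets of sites. The following will hold:
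\begin{enumerate}[label=(\arabic*)]
\item The root lies in each $R(\psi_i,0,0)$. The children of sites in $R(\theta,e,n)$ lie in $R(\theta,e,n+1)$. If $\theta\emb\theta'$ are no joins, we have $R(\theta,e,n)\subseteq R(\theta',e,n)$.
\item For $\theta=\pi(\theta_j)_j$ and $u\in R(\theta,e,n)$, we have $\pi\not\leq T(u)$ when $j$ is accepted by the children outside $R(\theta_j,e,n+1)$.
\item For $\theta=\Loop(h,x,\eta)$ and $n\geq n_e$, there are countably many trees $W_i$ such that no $\cB$-continuous $f:P\to R(\theta,e,n)^\uparrow\setminus\bigcup_i[W_i]$ validates $h\leq g\circ f$. For each $i$, the extension of $\bV^e$ by $x:=W_i$ is an environment $\bV^{e'}$ with $n_{e'}>n$, and we have $W_i\cap X_{n_{e'}}\subseteq R(\eta,e',n_{e'})$.
\end{enumerate}
We proceed by recursion on $n$. At step $n$, the sets on level $n$ have received countably many Borel subsets from earlier steps. We close them under the last part of (1), and then they are final. It remains to put sites into sets on higher levels. For (2), we apply reflection to the analytic sets of sites at which the $\theta_j$ embed, using part (a) of the theorem for $\beta_n$. We put the complements of the resulting Borel sets into $R(\theta_j,e,n+1)$. For (3), we use Lemma~\ref{lem:definable} and choose sufficiently high new starting levels, from an infinite supply that is reserved for step $n$. When a Borel set is to be put into the set for a join, it is covered by the coanalytic sets on which the components fail to embed. So we can split it into Borel pieces accordingly \cite[Theorem~28.5]{kechris}.

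\emph{The automaton.} Add to $\cB$ all sets $R(\theta,e,n)$ and all levels of the trees in our environments. By recursion on $n$, refine the topology of $X_n$ to a zero-dimensional Polish topology in which the sets from $\cB$ are clopen and the predecessor map is continuous. Identify $X_n$ with a closed subset of $\omega^\omega$, add its basic clopen sets to $\cB$, and enumerate $\cB$. The \emph{state} $c_n(u)$ of $u\in X_n$ consists of the following data:
\begin{itemize}
\item the state of the parent of $u$,
\item for each $e$ with $n_e\leq n$, the downward closed set of those $\theta$ that are no joins and have $u\notin R(\theta,e,n)$, ordered by inclusion,
\item the first $n$ digits of $u$ and of each of its predecessors, ordered by size,
\item bits that say whether $u$ lies in the trees of the environments with $n_e\leq n$, and whether $u$ and its predecessors lie in the first $n$ sets of $\cB$, ordered by equality.
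\end{itemize}
By Theorem~\ref{thm:bqo}, the range of the Borel map $c_n$ is a countable bqo under the product order. For $k$ in this range, the set $N(k)=\{u\in X_n\,|\,c_n(u)\leq k\}$ is closed and non-empty. Note that $u\in R(\theta,e,n)$ entails $N(c_n(u))\subseteq R(\theta,e,n)$.

Consider the choice between the blocks $T(u)$ with $u\in N(k)$, where the leaves are labelled by $c_{n+1}$. By part (b) of the theorem for $\beta_n$, it is equivalent to a machine $\pi_k$ with labels in the range of $c_{n+1}$. The sites of $U$ are the sequences $(k_0,\ldots,k_n)$ in which $k_0$ is the state of the root and each $k_{m+1}$ occurs as a label in $\pi_{k_m}$. The block of such a site is $\pi_{k_n}$.

Each $k_{n+1}$ lies below the state of a child of some site in $N(k_n)$. Hence the parents of all sites in $N(k_{n+1})$ lie in $N(k_n)$. For an infinite branch $(k_n)$, pick sites $u_n\in N(k_n)$. The digits of their predecessors on any fixed level are bounded. By compactness, we get $y\in Y$ with $y|n\in N(k_n)$ for all $n$. Due to the bits, $y$ is unique and depends $\cB$-continuously on the branch. We give the branch the label $g(y)$. Then we have $T\emb U$, since II can ensure that the site of I always lies in $N(k_n)$, where $k_n$ is her current state.

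\emph{The obstructions persist.} We interpret the trees of $\bV^e$ in $U$ via the corresponding bits, from level $n_e$ on.

\begin{claim}
If a site of $U$ on level $n\geq n_e$ has a state $k$ with $N(k)\subseteq R(\theta,e,n)$, then $\theta$ does not embed at this site under $\bV^e$.
\end{claim}

By (1), the claim gives the lemma, and its assumption passes to all later sites. We prove it by induction on $\theta$. For a join, the assumption holds for some component, as $k$ is the state of some site. For a variable $x$, no site in $N(k)$ or above lies in the tree $V^e_x$, so that the corresponding bit is never set.

Assume that $\theta=\pi(\theta_j)_j$ embeds. Then some later site, on level $m$ and with state $k'$, has $\pi\leq\pi_{k'}$, where $j$ is accepted by the children at which $\theta_j$ embeds. As $\pi$ is irreducible, we get $\pi\leq T(u)$ for a single $u\in N(k')\subseteq R(\theta,e,m)$. Here $j$ is accepted by the children $u'$ with $c_{m+1}(u')\geq k''$ for the state $k''$ of some site at which $\theta_j$ embeds. Such a $u'$ lies outside $R(\theta_j,e,m+1)$, because otherwise this set would contain $N(k'')$, against the induction hypothesis. So we have a contradiction with (2).

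Finally, assume that $\theta=\Loop(h,x,\eta)$ embeds. By (3) and the induction hypothesis for $\eta$, the trees $W_i$ are small when interpreted in $U$. Lemma~\ref{lem:escape} gives a continuous map from $P$ into the branches of $U$ through our site, which avoids these trees. If we pass to the associated points of $Y$, we get a $\cB$-continuous map into $R(\theta,e,n)^\uparrow\setminus\bigcup_i[W_i]$ that contradicts (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:induction} for limit $\alpha$]
All terms in this proof are without variables. For (b), consider the terms $\psi$ for which $\psi\emb T$ fails. By Theorem~\ref{thm:bqo}, this upward closed set is generated by finitely many $\psi_i$. Take $U$ from Lemma~\ref{lem:approx}, and an equivalent term $\theta$ from Theorem~\ref{thm:normal}. Then $\theta$ lies above no $\psi_i$, and hence we have
\begin{equation}\label{eq:exact}
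T\emb\theta\emb T.
\end{equation}
So $T^\flat=Z*2^\alpha$ is equivalent to the machine $\theta^\flat$.

For (a), let $Z$ be a singleton. We view $Q$ as a part of $\cD(Q)$, and we extend $\bB$ by $B_D=\bigcap_{q\in D}B_q$. The terms $\theta$ over $\cD(Q)$ with $A\leq\theta^\flat$ are generated by finitely many $\theta_i$. By Lemma~\ref{lem:definable}, it suffices to show that an analytic family $\bB$ has $A\leq(2^\alpha,\bB)$ precisely if $\theta_i\emb(T,\bB)$ holds for some $i$. The direction from right to left follows by transitivity. Now assume that no $\theta_i$ embeds. By reflection, this remains true for a Borel family of supersets $B'_q\supseteq B_q$. Label $T$ by $g(y)=\{q\,|\,y\in B'_q\}$, and take $\theta$ as in~\eqref{eq:exact}. Then $A\leq(2^\alpha,\bB)$ would give $A\leq\theta^\flat$ and hence $\theta_i\emb\theta\emb(T,g)$ for some $i$, which is false.
\end{proof}

We can now derive the result that was stated in the introduction.

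\begin{proof}[Proof of Theorem~\ref{thm:main}]
An array of labelled Borel orders involves countably many orders and labels. So we may assume that the labels form a countable bqo. By~\cite{hms}, we may also assume that all orders are Borel subsets of $2^\alpha$, for a single countable limit ordinal $\alpha$. Give the remaining points of $2^\alpha$ a new least label. By \eqref{eq:exact}, each of the resulting systems $T_N$ is equivalent to an automaton. Theorem~\ref{thm:bqo} yields an $N$ with $T_N\emb T_{N^-}$. By Lemma~\ref{lem:embedding}, the labelled order at $N$ embeds into the one at~$N^-$.
\end{proof}

It is a classical fact that the uncountable sections of a Borel set are indexed by an analytic set. For subsets of $2^\omega$, this is the case $L=\RR$ of the following result.

\begin{corollary}\label{cor:analytic}
Let $L$ be any linear order. For a Polish space $Z$, a countable ordinal $\alpha$ and a Borel set $B\subseteq Z\times2^\alpha$, the set of $z\in Z$ such that $L$ embeds into the section $B_z$ is analytic.
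\end{corollary}
\begin{proof}
We may assume that $\alpha$ is a limit. View Borel subsets of $2^\alpha$ as systems with labels $0<1$. By \eqref{eq:exact}, each is equivalent to a term. Among the terms for sets that contain a copy of $L$, there are finitely many minimal ones up to equivalence. By Lemma~\ref{lem:embedding}, the order $L$ embeds into $B_z$ precisely if one of them embeds into the system for $B_z$. This condition is analytic by Lemma~\ref{lem:definable}.
\end{proof}

We end with two questions that our proof does not settle.

\begin{remark}
Theorem~\ref{thm:main} is about arbitrary embeddings. We have used the axiom of choice to select strategies at uncountably many sites, and we do not claim that the resulting maps are Borel. The analytic conditions in Lemma~\ref{lem:definable} suggest that a more uniform construction may give Borel embeddings. Secondly, Borel determinacy enters through Lemma~\ref{lem:det}, and it is not provable in second order arithmetic. In contrast, Fra\"iss\'e's conjecture for countable orders follows from $\Pi^1_1$-comprehension~\cite{montalban-fraisse}. It would be interesting to know whether the passage from countable to Borel orders requires a substantial increase in logical strength.
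\end{remark}

\end{document}
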